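\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[theo]{Question}
\newcommand{\Out}{\mathrm{Out}(F_N)}
\newcommand{\FF}{\mathcal{FF}_N}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\ba}{\mathbf{a}}

\title{Undistorted purely fully irreducible subgroups of $\Out$\\ are convex cocompact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\ge 3$. We show that a finitely generated subgroup of $\Out$ quasi-isometrically embeds in the free factor complex if and only if it is undistorted and all its elements of infinite order are fully irreducible. This is the analogue for free groups of a theorem of Bestvina, Bromberg, Kent and Leininger on mapping class groups. We deduce a converse to a theorem of Dowdall and Taylor: a purely fully irreducible subgroup of $\Out$ that defines a hyperbolic extension of $F_N$ is convex cocompact. The proof attaches a positive pair of currents to almost every geodesic of the subgroup, and uses the thinness of the axis of this pair in outer space.
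\end{abstract}

\section*{Introduction}

Convex cocompact subgroups of mapping class groups were introduced by Farb and Mosher \cite{FM02}. By work of Kent and Leininger \cite{KeL08} and of Hamenst\"adt \cite{Ham05}, they are the finitely generated subgroups whose orbit maps to the curve complex are quasi-isometric embeddings. Bestvina, Bromberg, Kent and Leininger \cite{BBKL} found a characterization that does not refer to any auxiliary space: these are exactly the undistorted, purely pseudo-Anosov subgroups.

A finitely generated subgroup $\Gamma\subseteq\Out$ is \emph{convex cocompact} if its orbit maps to the free factor complex $\FF$ are quasi-isometric embeddings. Hamenst\"adt and Hensel \cite{HH18} and Dowdall and Taylor \cite{DT18,DT19} described these groups through contraction properties of their orbits in outer space. Two conditions are clearly necessary. The group $\Gamma$ must be \emph{undistorted}: its word metric is quasi-isometric to the one induced from $\Out$. It must also be \emph{purely fully irreducible}: no element of infinite order preserves the conjugacy class of a nontrivial proper free factor.

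To our knowledge, it was not known whether these conditions are sufficient, even for groups whose orbits are quasi-isometrically embedded in outer space. The proof in \cite{BBKL} rests on the Masur--Minsky distance formula. No such formula is available for $\Out$, where stabilizers of free factors can be exponentially distorted \cite{HM13b}. Our main result is that the two conditions do suffice.

\begin{theo}\label{main}
Let $N\ge 3$. A finitely generated subgroup of $\Out$ is convex cocompact if and only if it is undistorted and purely fully irreducible.
\end{theo}

In particular, undistorted purely fully irreducible subgroups are word hyperbolic, and they are stable in $\Out$ by \cite{ADT17}.

The preimage $E_\Gamma$ of $\Gamma$ in $\mathrm{Aut}(F_N)$ is an extension of $\Gamma$ by $F_N$. Say that $\Gamma$ is \emph{purely atoroidal} if no element of infinite order fixes a nontrivial conjugacy class. Dowdall and Taylor proved that $E_\Gamma$ is hyperbolic when $\Gamma$ is convex cocompact and purely atoroidal \cite[Theorem 1.1]{DT18}. Reducible atoroidal automorphisms show that the converse fails in general. They obtained a converse in \cite{DT17}, under a uniform geometric hypothesis on the axes in $E_\Gamma$ of the elements of proper free factors. We show that reducible elements are the only obstruction.

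\begin{theo}\label{extensions}
Let $N\ge 3$, and let $\Gamma\subseteq\Out$ be finitely generated and purely fully irreducible. The following are equivalent.
\begin{enumerate}
\item The group $E_\Gamma$ is hyperbolic.
\item The group $\Gamma$ is undistorted and purely atoroidal.
\item The group $\Gamma$ is convex cocompact and purely atoroidal.
\end{enumerate}
\end{theo}

Our strategy comes from Horbez's identification of the Poisson boundary of $\Out$ \cite{Hor16a}. A pair of currents is \emph{positive} if no tree is dual to both. Simplifying Hamenst\"adt's lines of minima \cite{Ham14}, Horbez attaches to such a pair an axis in outer space, and shows with a height function that this axis is as thin as a line. The ergodic theorem then forces a bilateral random walk to visit the axis with positive frequency. We apply this scheme to an arbitrary invariant measure on the space of bi-infinite geodesics of $\Gamma$. A geodesic never repeats a point, so thinness of the axis forces it to make linear progress in $\FF$.

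The difficulty is to find the positive pair. For a random walk, it comes from the independence of past and future. Here, recurrence shows that past and future both determine arational trees, but these trees might be equivalent, as the two ends of a horocycle are. We rule this out using undistortion. We construct a Lipschitz function which is comparable to the distance to a far point of the geodesic and is monotone under unfolding. It allows us to show that the geodesic can be followed, up to a small linear error, by unfolding along the lamination determined by its future. The same holds in reverse for its past. If the two laminations were equal, we would get an unfolding path that travels far and comes back, and we show that no such path exists. A lemma of Olshanskii on polygons then lets us pass from generic geodesics to all geodesics.

Two further ideas are borrowed. Lemma \ref{transport} is a variant of the combings of Hatcher and Vogtmann \cite{HV96} and of Handel and Mosher \cite{HM13a}. The averaging that produces our invariant measures is modelled on that of Karlsson and Ledrappier \cite{KaL06}.

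\begin{question}
Is every finitely generated, purely fully irreducible subgroup of $\Out$ convex cocompact? This is the analogue of a question of Farb and Mosher \cite{FM02}. Our proof uses undistortion in an essential way, and does not answer it.
\end{question}

\section{Preliminaries on trees and currents}

\subsection{Outer space and its spine}

Fix $N\ge 3$ and a basis $e_1,\dots,e_N$ of $F_N$. We write $CV_N$ for outer space \cite{CV86}, $\overline{CV_N}=CV_N\cup\partial CV_N$ for its compactification, and $cv_N$, $\overline{cv_N}$ for their unprojectivized versions. The translation length of $g$ in $T$ is denoted by $\|g\|_T$. For $S\in cv_N$ and $T\in\overline{cv_N}$, let $\Lip(S,T)$ be the supremum of the ratios $\|g\|_T/\|g\|_S$. It is attained on a finite set that depends only on $S$, so it is continuous in $T$. For $T\in cv_N$ it is the least Lipschitz constant of an equivariant map $S\to T$ \cite{FM11}.

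The vertices of the \emph{spine} $K_N$ are the free, minimal, simplicial $F_N$-trees without vertices of valence $2$. Two of them are adjacent if one is obtained from the other by equivariantly collapsing edges. We denote by $d$ the metric of this connected, locally finite graph, on which $\Out$ acts properly and cocompactly. We view vertices of $K_N$ as points of $cv_N$ by giving length $1$ to all edges. Let $R$ be the Cayley tree of our basis. Then $\Lip(R,\gamma R)\ge 1$, and this quantity tends to infinity as $\gamma$ leaves every finite subset of $\Out$.

The free factor complex $(\FF,d_{\mathcal F})$ is Gromov hyperbolic \cite{BF14}. We fix a vertex $\ast$, denote Gromov products by $(x\cdot y)_z$, and write $\psi:CV_N\to\FF$ for the usual coarsely equivariant projection.

\subsection{Arational trees and currents}

Let $\langle\cdot,\cdot\rangle$ be the continuous, invariant intersection form between trees in $\overline{cv_N}$ and currents \cite{KL09}. It satisfies $\langle T,\eta_g\rangle=\|g\|_T$, where $\eta_g$ is the counting current of $g$. We say that $T$ and $\eta$ are \emph{dual} if $\langle T,\eta\rangle=0$. This happens exactly when $\Supp(\eta)$ is contained in the dual lamination $L(T)$ \cite{KL10}. Trees in $cv_N$ are not dual to any nonzero current. A pair of currents is \emph{positive} if no tree in $\overline{cv_N}$ is dual to both.

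Let $\mathcal M_N$ be the closure, in the compact space of projective currents, of the set of classes $[\eta_g]$ with $g$ primitive. We often use the same letter for a current and its class. A tree $T\in\partial CV_N$ is \emph{arational} if no leaf of $L(T)$ is carried by a proper free factor.

\begin{theo}[Bestvina--Reynolds \cite{BR15}, Hamenst\"adt \cite{Ham12}]\label{BR}
There is a continuous equivariant map $\partial\psi$ from the space of arational trees to $\partial\FF$, such that $\partial\psi(T)=\partial\psi(T')$ if and only if $L(T)=L(T')$. Moreover:
\begin{enumerate}
\item Suppose that $S_k\in CV_N$ converges to $T\in\partial CV_N$. If $T$ is arational, then $\psi(S_k)$ converges to $\partial\psi(T)$. Otherwise $\psi(S_k)$ has no accumulation point in $\partial\FF$.
\item If $\eta\in\mathcal M_N$ is dual to an arational tree $T$, then every tree $T'$ dual to $\eta$ is arational, and $L(T')=L(T)$.
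\end{enumerate}
\end{theo}

\begin{theo}[Reynolds \cite{Rey12}; see \cite{Hor16b} for measurability]\label{reducing}
There is a measurable equivariant map $\Theta$ that assigns to every non-arational tree in $\partial CV_N$ a nonempty finite set of conjugacy classes of nontrivial proper free factors. An arational tree is either free, or dual to an arational measured lamination on a surface with one boundary component.
\end{theo}

We call $\eta\in\mathcal M_N$ \emph{arational} if it is dual to an arational tree $T$, and we then let $\xi(\eta):=\partial\psi(T)$. By Theorem \ref{BR}, this is well defined, and two arational currents $\eta,\eta'$ form a positive pair if and only if $\xi(\eta)\neq\xi(\eta')$.

\begin{lemma}\label{currents}
Let $\eta$ and $\eta_k$, $k\in\mathbb N$, be arational currents.
\begin{enumerate}
\item The support of $\eta$ depends only on $\xi(\eta)$, and none of its leaves is carried by a proper free factor.
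\item If $\eta_k\to\eta$, then $\xi(\eta_k)\to\xi(\eta)$. If $\xi(\eta_k)\to\xi(\eta)$, then every accumulation point $\eta'$ of $(\eta_k)$ is arational, with $\xi(\eta')=\xi(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T$ be dual to $\eta$. The second assertion holds because $\Supp(\eta)\subseteq L(T)$. If $T$ is free, then $\Supp(\eta)$ has no isolated leaf. The non-isolated leaves of $L(T)$ form a minimal lamination \cite[Proposition 4.2]{BR15}, which is therefore $\Supp(\eta)$.

If $T$ comes from a surface, the recurrent leaves of $L(T)$ are those of the minimal surface lamination, together with the boundary curve. So it is enough to exclude the boundary curve from $\Supp(\eta)$. In a rose onto which the surface retracts, the Whitehead graph of this curve is a circle through all vertices. By Whitehead's cut vertex lemma, its square is not a subword of any primitive cyclic word. As $\eta\in\mathcal M_N$, the curve is not in $\Supp(\eta)$.

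(2) Let $T_k$ be dual to $\eta_k$, and let $(T',\eta')$ be an accumulation point of $(T_k,\eta_k)$. Then $T'$ is dual to $\eta'$. The first claim follows from Theorem \ref{BR}(2) and the continuity of $\partial\psi$. For the second, approximate the $T_k$ by trees $S_k\in CV_N$ such that, along a subsequence, $S_k\to T'$ and $\psi(S_k)\to\xi(\eta)$. Then apply Theorem \ref{BR}(1).
\end{proof}

\subsection{Axes in outer space}

The next lemma is where we use the axes and the height function of \cite{Hor16a}.

\begin{lemma}\label{axis}
Let $(\eta_1,\eta_2)$ be a positive pair of arational currents. Let $\gamma_k\in\Out$ be distinct elements such that the pairs $\gamma_k^{-1}([\eta_1],[\eta_2])$ stay in a compact set of positive pairs. Then $d_{\mathcal F}(\ast,\gamma_k\ast)\to\infty$.
\end{lemma}

\begin{proof}
For $S\in cv_N$, let
\[
L_{\eta_1,\eta_2}(S):=\max_{T\in\overline{CV_N}}\ \frac{\Lip(S,T)}{\max_i\langle T,\eta_i\rangle/\langle S,\eta_i\rangle},
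\qquad
\sigma(S):=\log\frac{\langle S,\eta_2\rangle}{\langle S,\eta_1\rangle}.
\]
The first quantity is finite, invariant, and continuous in the positive pair. So there is $L$ such that all trees $\gamma_kR$ belong to the axis $\{S\mid L_{\eta_1,\eta_2}(S)\le L\}$. Any two trees $S,S'$ in this axis satisfy
\[
\Lip(S,S')\,\Lip(S',S)\le L^2e^{|\sigma(S)-\sigma(S')|}.
\]
Hence a bounded interval contains only finitely many of the heights $\sigma(\gamma_kR)$, and $|\sigma(\gamma_kR)|\to\infty$. Every accumulation point of $(\gamma_kR)$ in $\overline{CV_N}$ is therefore dual to $\eta_1$ or to $\eta_2$, so it is arational. We conclude by Theorem \ref{BR}(1).
\end{proof}

A pair $(x,y)$ of vertices of $\FF$ is \emph{$r$-rigid} if only finitely many elements of $\Out$ move both $x$ and $y$ by at most $r$.

\begin{lemma}\label{rigid}
Let $(\eta_1,\eta_2)$ be a positive pair of arational currents, and let $r>0$. There is $t$ such that $(x,y)$ is $r$-rigid whenever $(x\cdot\xi(\eta_1))_\ast\ge t$ and $(y\cdot\xi(\eta_2))_\ast\ge t$.
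\end{lemma}

\begin{proof}
Otherwise, there are $x_k\to\xi(\eta_1)$, $y_k\to\xi(\eta_2)$ and distinct elements $\gamma_k$ that move $x_k$ and $y_k$ by at most $r$. The geodesics $[x_k,y_k]$ pass within bounded distance of $\ast$, so $d_{\mathcal F}(\ast,\gamma_k\ast)$ is bounded. It follows that $\gamma_k\xi(\eta_i)\to\xi(\eta_i)$ for $i=1,2$. By Lemma \ref{currents}(2), the pairs $\gamma_k([\eta_1],[\eta_2])$ stay in a compact set of positive pairs. This contradicts Lemma \ref{axis}, applied to the elements $\gamma_k^{-1}$.
\end{proof}

\section{Unfoldings}

In this section, a \emph{tree} is a vertex of $K_N$. A \emph{pointed tree} is a tree with a base point $v$, whose orbit is added to the vertex set. In both cases there are fewer than $3N$ orbits of edges. We identify a line in a tree with its pair of endpoints in $\partial F_N$.

A continuous function between trees is \emph{monotone} on a segment or a line if its restriction has connected point preimages. A \emph{map} $f:U\to X$ is always equivariant, sends vertices to vertices, and is monotone on edges. Maps of pointed trees preserve base points. The \emph{$f$-length} of an edge is the length of its image. The edges of $f$-length $0$ form a forest in $U/F_N$, so
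\begin{equation}\label{local}
\text{$f$ is monotone on a line if it is monotone on all its subpaths with $3N$ edges.}
\end{equation}
Given a current $\eta$, we write $U\succeq_\eta X$ if some map $U\to X$ is monotone on every leaf of $\Supp(\eta)$. We think of $U$ as an unfolding of $X$ along $\eta$.

We also need a pointed version. Let $\ba=(a_1,\dots,a_N)$ be a basis of $F_N$. Let $\mathcal P_\ba$ be the graph whose vertices are the pointed trees with base point on the axis of $a_1$, with edges given by pointed collapses. Its metric is denoted by $d_\ba$. A map between vertices of $\mathcal P_\ba$ is \emph{legal} if it is monotone on each segment $[v,a_iv]$. We then write $U\succeq_\ba X$. The translates of these segments cover $U$, so $\succeq_\ba$ is transitive. A legal map is monotone on the axis of $a_1$.

Forgetting the base point is $1$-Lipschitz. Conversely, every tree has a \emph{standard base point}, namely the center of the tripod with ends $a_1^{-\infty}$, $a_1^{+\infty}$, $a_2^{+\infty}$. It is preserved by collapses, so it defines a $1$-Lipschitz map $K_N\to\mathcal P_\ba$.

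\subsection{Moving the target}

\begin{lemma}\label{transport}
Let $f:U\to X$ be a map, and let $d(X,X')\le m$. There is a map $f':U'\to X'$ such that
\begin{enumerate}
\item $f'$ is monotone on every line on which $f$ is monotone,
\item $d(U,U')\le 2m$, and
\item if the edges of $f$-length less than $(3N)^m$ form a forest in $U/F_N$, then $d(U,U')\le 2$.
\end{enumerate}
The same holds for legal maps between vertices of $\mathcal P_\ba$, with $d_\ba$ in place of $d$.
\end{lemma}

\begin{proof}
Assume first that $X$ and $X'$ are adjacent. If there is a collapse $\pi:X\to X'$, take $U':=U$ and $f':=\pi\circ f$. Among $3N$ consecutive edges of a geodesic, at least one is not collapsed. So an edge of $f$-length at least $3Nk$ has $f'$-length at least $k$.

Suppose now that there is a collapse $\pi:X'\to X$. Collapse the edges of $f$-length $0$ to get a tree $\overline U$, and subdivide $\overline U$ so that $f$ sends edges to edges. Each edge of $X$ has a unique lift to $X'$. For every vertex $u$ of the subdivision, consider the lifts of the images of the edges at $u$. Let $Y_u$ be the subtree of the finite tree $\pi^{-1}(f(u))$ spanned by their initial points, and also by the base point of $X'$ if $u$ is the base point. Equivariantly replace each $u$ by a copy of $Y_u$. This gives a tree $U'$ that collapses onto $\overline U$, with a natural map $f':U'\to X'$.

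Consider a segment or line of $\overline U$ on which $f$ is injective. Its lift to $U'$ is sent to the lifts of the edges of a geodesic of $X$, joined by geodesics in the fibers of $\pi$. So $f'$ is injective on this lift. This proves (1). In the pointed case it shows that $f'$ is injective on each $[v,a_iv]$, and hence that the base point of $U'$ lies on the axis of $a_1$. The distance from $U$ to $U'$ is at most $2$. Each edge of positive $f$-length persists as an edge of $U'$, and its length does not decrease.

In general, we iterate along a path from $X$ to $X'$, which gives (1) and (2). The edges of $f$-length at least $(3N)^m$ persist through all the steps. Collapsing all other edges in $U$ or in $U'$ therefore gives the same tree. Under the hypothesis of (3), this tree is free, so it is equal or adjacent to both $U$ and $U'$.
\end{proof}

\subsection{A monotone distance function}

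Let $Y\in\mathcal P_\ba$ be the Cayley tree of $\ba$, with its standard base point. For $X\in\mathcal P_\ba$, let
\[
D(X):=\sup\{d(U,Y)\mid U\succeq_\ba X\}.
\]

\begin{lemma}\label{potential}
Let $U,X\in\mathcal P_\ba$.
\begin{enumerate}
\item If there is a legal map $f:U\to X$ for which all edges have $f$-length at most $M$, then $d_\ba(U,X)\le 6NM+1$.
\item There is a sequence $Y=U_0,U_1,\dots,U_k=X$ with $U_j\succeq_\ba X$ and $d_\ba(U_j,U_{j+1})\le 2$.
\item The function $D$ is finite and $2$-Lipschitz on $\mathcal P_\ba$. We have $D(X)\ge d(X,Y)$ and $D(Y)\le 1$. If $U\succeq_\ba X$, then $D(U)\le D(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a legal map, collapse the edges of length $0$, subdivide, and factor the resulting map into Stallings folds \cite{Sta83}. The segments $[v,a_iv]$ and the axis of $a_1$ embed in $X$, so they embed in every intermediate tree. These trees thus belong to $\mathcal P_\ba$ and map legally to $X$. A half-completed fold collapses onto the trees before and after the fold, so each fold moves by at most $2$. In (1) there are at most $3NM$ folds. For (2), start from the legal map $Y\to X$ which is linear on edges.

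Suppose that $U\succeq_\ba Y$. Each segment $[v,a_iv]$ of $U$ then contains exactly one edge that is not collapsed. So at most $N$ orbits of edges survive, and the map is a collapse onto $Y$. Hence $D(Y)\le 1$. Lemma \ref{transport} shows that $D$ is $2$-Lipschitz, so it is finite by (2). The other assertions hold because $\succeq_\ba$ is reflexive and transitive.
\end{proof}

\subsection{Unfoldings along arational currents}

We first show that an unfolding path cannot travel far and then come back.

\begin{lemma}\label{noreturn}
There is $C_0=C_0(N)$ such that, for every arational current $\eta$ and all trees $W\succeq_\eta V\succeq_\eta X$, we have
\[
d(V,W)\le 2\,d(X,W)+C_0 .
\]
\end{lemma}

\begin{proof}
Let $f_1:W\to V$ and $f_2:V\to X$ be the given maps. By Lemma \ref{currents}(1), each leaf of $\Supp(\eta)$ crosses every orbit of edges of $W$. So $f_2f_1$ is a map.

The oriented leaves form a subshift over the oriented edges of $W/F_N$. Choose a minimal subshift inside it. Let $\mathcal R$ be the directed graph whose vertices are its words of length $3N$, and whose edges are its words of length $3N+1$. This graph is strongly connected, its size is bounded in terms of $N$, and it maps to $W/F_N$ by reading last letters. Let $B\subseteq F_N$ be the image of $\pi_1(\mathcal R)$. It carries a leaf of $\Supp(\eta)$, so it is not contained in a proper free factor.

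By strong connectivity, $B$ is generated by elements $b_i$ represented by directed loops of bounded length at a common vertex. Let $\mathcal B$ be the set of all $b_i$ and all products $b_ib_j$. These elements have bounded translation length in $W$. By \eqref{local}, both $f_1$ and $f_2f_1$ are monotone on their axes in $W$. Therefore $f_2$ is monotone on their axes in $V$.

Lemma \ref{transport} gives a map $f':V'\to W$ which is monotone on the axes of the elements of $\mathcal B$, with $d(V,V')\le 2d(X,W)$. Every orbit of edges of $V'$ is crossed by one of these axes. Otherwise all elements of $\mathcal B$ would be elliptic in a one-edge free splitting, and so would $B$ by Serre's lemma. So all edges of $V'$ have $f'$-length bounded in terms of $N$. Up to the action of $\Out$, this leaves finitely many possibilities for $(V',W)$, and $d(V',W)$ is bounded.
\end{proof}

The next lemma tells us when Lemma \ref{transport}(3) applies.

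\begin{lemma}\label{dichotomy}
Let $\eta$ be an arational current, and let $l>0$. There are an open neighborhood $\mathcal O$ of $\eta$ in $\mathcal M_N$ and an integer $M$ with the following property. Let $w$ be a primitive element with $[\eta_w]\in\mathcal O$. Let $f:U\to R$ be a map, possibly of pointed trees, which is monotone on the axis of $w$. Then either all edges have $f$-length at most $M$, or the edges of $f$-length less than $l$ form a forest in $U/F_N$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(w_k,f_k,U_k)$ with $[\eta_{w_k}]\to[\eta]$, in which some edge has $f_k$-length at least $k$. Let $S_k\in cv_N$ be obtained from $U_k$ by giving each edge its $f_k$-length. The covolume of $S_k$ tends to infinity, and hence so does $\lambda_k:=\Lip(R,S_k)$. After passing to a subsequence, $S_k/\lambda_k$ converges to some $T\in\overline{cv_N}$. Monotonicity gives $\|w_k\|_{S_k}=\|w_k\|_R$. Thus $T$ is dual to $\eta$, so it is arational.

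On the other hand, $U_k/F_N$ contains an embedded loop of length at most $3Nl$. It represents a primitive element $\alpha_k$ with $\|\alpha_k\|_R\le\|\alpha_k\|_{S_k}\le 3Nl$. Along a subsequence, the conjugacy class of $\alpha_k$ is constant, and it is elliptic in $T$. This contradicts arationality.
\end{proof}

\begin{lemma}\label{closed}
For all trees $U$ and $X$, the set of $\eta\in\mathcal M_N$ such that $U\succeq_\eta X$ is closed.
\end{lemma}

\begin{proof}
Let $\eta_k\to\eta$. For $k$ large, every path of $3N$ edges in $U$ that lies in a leaf of $\Supp(\eta)$ also lies in a leaf of $\Supp(\eta_k)$. The lemma follows from \eqref{local}.
\end{proof}

\section{Generic geodesics in $\Gamma$}\label{sec-generic}

In this section and the next, $\Gamma\subseteq\Out$ is infinite, finitely generated, undistorted and purely fully irreducible. Fix a finite symmetric generating set, with word length $|\cdot|$. There are $c>0$ and an integer $C\ge1$ such that
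\begin{equation}\label{undistorted}
c|\gamma|-C\le d(R,\gamma R)\le C|\gamma|\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
Let $\Omega$ be the compact space of geodesics $\omega=(g_n)_{n\in\mathbb Z}$ in $\Gamma$ with $g_0=1$. The shift is given by $(\tau\omega)_n=g_1^{-1}g_{n+1}$. For a compact metrizable $\Gamma$-space $Z$, we extend it to $\Omega\times Z$ by $\tau(\omega,z)=(\tau\omega,g_1^{-1}z)$.

Fix an ergodic $\tau$-invariant probability measure $\mu$ on $\Omega$. A \emph{lift of $\mu$ to $Z$} is a $\tau$-invariant probability measure on $\Omega\times Z$ that projects to $\mu$. The goal of this section is the following statement.

\begin{prop}\label{generic}
There is $\ell>0$ such that, for $\mu$-a.e.\ $\omega$, there is a quasi-geodesic line $p:\mathbb R\to\FF$, with multiplicative constant $1$, which satisfies
\[
d_{\mathcal F}(g_m\ast,p(\ell m))=o(|m|)\qquad\text{as }m\to\pm\infty .
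\]
The endpoints of $p$ are the images under $\xi$ of a positive pair of arational currents.
\end{prop}

We will deduce it from the next proposition.

\begin{prop}\label{positive}
There is a lift of $\mu$ to $\mathcal M_N\times\mathcal M_N$ which is concentrated on positive pairs of arational currents.
\end{prop}

\subsection{Lifts to $\partial CV_N$}

The following lemma is our only use of pure full irreducibility.

\begin{lemma}\label{arational}
Every lift of $\mu$ to $\partial CV_N$ is concentrated on arational trees.
\end{lemma}

\begin{proof}
Otherwise the map $\Theta$ of Theorem \ref{reducing} takes some value $\mathcal A$ on a set of positive measure. By Poincar\'e recurrence, there is $\omega$ with $g_n^{-1}\mathcal A=\mathcal A$ for infinitely many $n$. The $g_n$ are distinct, so the stabilizer of $\mathcal A$ in $\Gamma$ is infinite. As $\Out$ is virtually torsion-free, this stabilizer contains an element of infinite order. A power of this element preserves the conjugacy class of a nontrivial proper free factor, a contradiction.
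\end{proof}

\subsection{Following the geodesic by unfolding}

For $(\omega,\eta)\in\Omega\times\mathcal M_N$ and $m\ge0$, let
\[
u_m^{\pm}(\omega,\eta):=\min\{d(V,R)\mid V\succeq_\eta g_{\mp m}R\}.
\]
Thus $u_m^+$ is small when $R$ can almost be reached from $g_{-m}R$ by unfolding along $\eta$. These functions have closed sublevel sets, by Lemma \ref{closed} and the local finiteness of $K_N$. Lemma \ref{transport} gives $|u^+_{m+1}-u^+_m|\le 2C$, and the definition gives $|u^+_{m+1}\circ\tau-u^+_m|\le C$. So $\limsup u^+_m/m$ is $\tau$-invariant, and the same holds for $u_m^-$.

\begin{prop}\label{tracking}
For every $\varepsilon>0$, there are lifts $\nu_+$ and $\nu_-$ of $\mu$ to $\mathcal M_N$, concentrated on arational currents, such that $\limsup_m u_m^\pm/m\le\varepsilon$ holds $\nu_\pm$-almost everywhere.
\end{prop}

\begin{proof}
By reversing time, it is enough to construct $\nu_+$.

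\smallskip\noindent\emph{Step 1: a lift to arational currents.}
For $h\ge1$, let $\lambda_h$ be the law of
\[
\tau^j\big(\omega,\ g_h[R],\ g_h[\eta_{e_1}]\big)\in\Omega\times\overline{CV_N}\times\mathcal M_N,
\]
where $\omega$ has law $\mu$ and $j$ is independent and uniform in $\{0,\dots,h-1\}$. From now on, $h$ ranges over a subsequence along which $\lambda_h$ converges weakly. The limit $\lambda$ is a lift of $\mu$. The continuous function
\[
(\omega,T,\eta)\mapsto\frac{\langle T,\eta\rangle}{\Lip(R,T)\,\langle R,\eta\rangle}
\]
is at most $1/\Lip(R,g_j^{-1}g_hR)$ at the above point. This bound tends to $0$ as $h-j\to\infty$. Hence $T$ is dual to $\eta$ for $\lambda$-a.e.\ $(\omega,T,\eta)$. By Lemma \ref{arational}, the projection $\nu$ of $\lambda$ to $\Omega\times\mathcal M_N$ is concentrated on arational currents.

\smallskip\noindent\emph{Step 2: choice of constants.}
Choose an integer $s\ge\max(14/c,\,3/\varepsilon)$, and let
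\[
q:=\frac{c}{5C},\qquad \theta:=\frac1{2Cs^2},\qquad l:=(3N)^{Cs}.
\]
Take a finite union of neighborhoods given by Lemma \ref{dichotomy}. We get an open set $\mathcal O\subseteq\mathcal M_N$ and an integer $M$ for which the conclusion of that lemma holds, with $\nu(\Omega\times\mathcal O)>1-q\theta/4$. Let
\[
M':=6NM+1,\qquad K:=(7+2Cs)M'+1 .
\]

\smallskip\noindent\emph{Step 3: selected times.}
Fix $\omega$ and $h$. Let $\ba$ be the image of the basis $(e_i)$ under a representative of $g_h$. Give the trees $X_j:=g_jR$ their standard base points, so that $X_h=Y$ in the notation of Lemma \ref{potential}. Let $D_j:=D(X_j)$. By that lemma and \eqref{undistorted},
\[
D_0\ge ch-C,\qquad D_h\le1,\qquad |D_{j+1}-D_j|\le 2C .
\]
A time $j\in\{0,\dots,h-1\}$ is \emph{bad} if $g_j^{-1}[\eta_{a_1}]\notin\mathcal O$. A time $n\in\{0,\dots,h-1\}$ is \emph{selected} if
\begin{itemize}
\item[(a)] $D_j\ge D_n+c(n-j)/2$ for all $0\le j\le n$,
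\item[(b)] the interval $(n-m,n]$ contains at most $\theta m$ bad times, for all $1\le m\le n$, and
\item[(c)] $d(X_n,Y)\ge K$.
\end{itemize}

The sequence $D_j+cj/2$ drops by at least $ch/2-C-1$ in total, and by at most $2C$ at each step. Its running minima satisfy (a), so for $h$ large at least $qh$ times satisfy (a). Working from right to left, we can cover the times that fail (b) by disjoint intervals in which bad times have density greater than $\theta$. For $h$ large, the expected number of bad times is at most $q\theta h/4$, because $\mathcal O$ is open. So the expected number of times that fail (b) is at most $qh/4$. Finally, (c) fails for boundedly many times. For $h$ large, the expected number of selected times is therefore at least $qh/2$.

\smallskip\noindent\emph{Step 4: moving an unfolding back in time.}
Let $n$ be selected. By (c) and Lemma \ref{potential}(2), there is a legal map $f_0:U_0\to X_n$ with
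\[
K\le d(U_0,X_n)\le K+2 .
\]
Applying Lemma \ref{transport} repeatedly with $m=Cs$, we get legal maps $f_i:U_i\to X_{n-is}$ for all $i\le n/s$. Say that $U_i$ is \emph{shallow} if all its edges have $f_i$-length at most $M$. We always have $d_\ba(U_i,U_{i+1})\le 2Cs$. If $n-is$ is not bad and $U_i$ is not shallow, then Lemmas \ref{dichotomy} and \ref{transport}(3) give $d_\ba(U_i,U_{i+1})\le2$. So if none of $U_0,\dots,U_{i-1}$ is shallow, condition (b) yields
\begin{equation}\label{slow}
d_\ba(U_0,U_i)\le 2i+2Cs\cdot\theta is=3i .
\end{equation}

We claim that no $U_i$ is shallow. Otherwise, consider the first one that is. By Lemma \ref{potential}(1), we have $d_\ba(U_i,X_{n-is})\le M'$. Using (a), then \eqref{slow} and Lemma \ref{potential}(3), we get
\[
D_n+7i\le D_{n-is}\le D(U_0)+2(3i+M')\le D_n+6i+2M' .
\]
Thus $i\le 2M'$. But then
\[
K\le d(U_0,X_n)\le 3i+M'+Csi\le(7+2Cs)M',
\]
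contradicting the choice of $K$. This proves the claim, so \eqref{slow} holds for all $i\le n/s$. As $f_i$ is monotone on the axis of $a_1$, we obtain
\[
u^+_{is}\big(\tau^n(\omega,[\eta_{a_1}])\big)\le K+2+3i\qquad\text{for all }i\le n/s .
\]

\smallskip\noindent\emph{Step 5: passing to the limit.}
For $I\in\mathbb N$, let $E_I\subseteq\Omega\times\mathcal M_N$ be the closed set on which $u^+_{is}\le K+2+3i$ for all $i\le I$. By Steps 3 and 4, the projection of $\lambda_h$ gives it measure at least $q/2-Is/h$. Hence $\nu(E_I)\ge q/2$ for all $I$, and $\nu(\bigcap_IE_I)\ge q/2$. On this intersection, $\limsup u_m^+/m\le 3/s\le\varepsilon$.

Let $\nu_+$ be the normalized restriction of $\nu$ to the invariant set where $\limsup u_m^+/m\le\varepsilon$. Its projection to $\Omega$ is invariant and absolutely continuous with respect to $\mu$, so it equals $\mu$ by ergodicity.
\end{proof}

\subsection{Past and future form a positive pair}

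\begin{proof}[Proof of Proposition \ref{positive}]
Apply Proposition \ref{tracking} with $\varepsilon=c/30$. Disintegrate $\nu_-$ and $\nu_+$ over $\mu$, and let $\nu:=\int\nu_-^\omega\otimes\nu_+^\omega\,d\mu(\omega)$. This is a lift of $\mu$, concentrated on pairs $(\eta_-,\eta_+)$ of arational currents. Assume that the invariant set where $\xi(\eta_-)=\xi(\eta_+)$ has positive measure. On this set, $\eta_-$ and $\eta_+$ have the same support by Lemma \ref{currents}(1), so they define the same relation $\succeq$.

By invariance of $\nu$, for every large $m$ this set contains a point at which
\[
u_m^+(\tau^m(\omega,\eta_+))\le2\varepsilon m\qquad\text{and}\qquad u_m^-(\omega,\eta_-)\le2\varepsilon m .
\]
So there are trees $V\succeq R$ and $W\succeq g_mR$ with $d(V,g_mR)\le2\varepsilon m$ and $d(W,R)\le2\varepsilon m$. Lemma \ref{transport} gives $W'\succeq V$ with $d(W,W')\le4\varepsilon m$. Then $d(R,W')\le6\varepsilon m$. Lemma \ref{noreturn}, applied to $W'\succeq V\succeq R$, gives $d(V,W')\le12\varepsilon m+C_0$. Therefore
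\[
cm-C\le d(R,g_mR)\le d(R,W')+d(W',V)+d(V,g_mR)\le20\varepsilon m+C_0,
\]
which is false for $m$ large.
\end{proof}

\subsection{Linear progress}

\begin{proof}[Proof of Proposition \ref{generic}]
Let $\nu$ be given by Proposition \ref{positive}. Passing to an ergodic component, we may assume that $\nu$ is ergodic. Write $x_j:=g_j\ast$. By Kingman's theorem, $d_{\mathcal F}(\ast,x_m)/|m|$ converges almost surely to a constant $\ell\ge0$ as $m\to\pm\infty$.

Choose a compact set $E_0$ of positive measure that consists of triples $(\omega,\eta_-,\eta_+)$ with $(\eta_-,\eta_+)$ positive and arational. By Lemma \ref{currents}(2), the Gromov product $(\xi(\eta_-)\cdot\xi(\eta_+))_\ast$ is bounded on $E_0$. For a.e.\ $z=(\omega,\eta_-,\eta_+)$, let $p$ be a quasi-geodesic line joining $\xi(\eta_-)$ and $\xi(\eta_+)$, with multiplicative constant $1$ and uniform additive constant. There is a constant $r$, independent of $z$, such that $x_j$ lies within $r$ of $p$ whenever $\tau^jz\in E_0$. Choose $r'$ such that, if two points within $r$ of $p$ are at least $r'$ apart, then their nearest points on $p$ have parameters at least $1$ apart.

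By Lemma \ref{axis}, $d_{\mathcal F}(\ast,x_j)$ tends to infinity along the return times of $z$ to $E_0$. So there are an integer $J$ and a subset $E\subseteq E_0$ of positive measure such that $d_{\mathcal F}(\ast,x_j)\ge r'$ whenever $z\in E$, $j\ge J$ and $\tau^jz\in E_0$. By Birkhoff's theorem, the visits of a.e.\ $z$ to $E$ have positive density. Keep every $J$-th visit. The corresponding points $x_j$ lie within $r$ of $p$, and they are pairwise at least $r'$ apart. Hence $\max_{j\le n}d_{\mathcal F}(\ast,x_j)$ grows linearly with $n$, and $\ell>0$.

Birkhoff's theorem also shows that every time $m$ is within $o(|m|)$ of a visit to $E_0$. So $x_m$ is within $o(|m|)$ of a point $p(t_m)$, with $|t_m|=\ell|m|+o(|m|)$. The steps of $(x_m)$ are bounded, so the sign of $t_m$ is eventually constant as $m\to+\infty$, and also as $m\to-\infty$. These two signs are almost surely opposite, because $d_{\mathcal F}(x_{-m},x_m)/2m$ converges to $\ell$ in probability. We conclude by reversing $p$ if necessary.
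\end{proof}

\section{From generic geodesics to all geodesics}

Drift is in general only upper semicontinuous in the measure, so Theorem \ref{main} is not a formal consequence of Proposition \ref{generic}. We will combine Lemma \ref{rigid} with the following fact. Two geodesic segments are \emph{$\kappa$-close} if their endpoints can be matched at distance at most $\kappa$.

\begin{lemma}[Olshanskii \cite{Ols91}; see also \cite{OOS09}]\label{polygon}
For every hyperbolic graph there is $\kappa\ge1$ with the following property. Let $b\ge\kappa$. Suppose that the sides of a geodesic $k$-gon are divided into two sets, of total lengths $\Sigma$ and $\Sigma'$, with $\Sigma\ge\kappa\max(bk,\Sigma')$. Then two distinct sides in the first set contain $\kappa$-close subsegments of length at least $b$, whose endpoints are vertices.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\Gamma$ is convex cocompact. Orbit maps from $\Out$ to $\FF$ are Lipschitz, so $\Gamma$ is undistorted. Its elements of infinite order have unbounded orbits in $\FF$, so they fix no vertex.

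Conversely, let $\Gamma$ be as in Section \ref{sec-generic}, and assume that it is not convex cocompact. Then there are $\gamma_k\in\Gamma$ with $n_k:=|\gamma_k|\to\infty$ and $d_{\mathcal F}(\ast,\gamma_k\ast)=o(n_k)$. Extend a geodesic from $1$ to $\gamma_k$ arbitrarily to a bi-infinite path $\omega_k$ in the Cayley graph. The shift $\tau$ acts on the compact space of all such paths with $g_0=1$. After passing to a subsequence, the measures
\[
\frac1{n_k}\sum_{0\le j<n_k}\delta_{\tau^j\omega_k}
\]
converge to an invariant probability measure $\mu$, which is supported on $\Omega$. Proposition \ref{generic} applies to its ergodic components. For $\mu$-a.e.\ $\omega$, we thus have a speed $\ell(\omega)>0$ and a line $p$, whose endpoints are the limits $\xi_\pm(\omega)$ of $x_m:=g_m\ast$ as $m\to\pm\infty$. Let $\kappa$ be given by Lemma \ref{polygon} for $\FF$, and let
\[
\bar\ell:=\int\ell\,d\mu>0,\qquad\beta:=\frac{\bar\ell}{4\kappa}.
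\]

\smallskip\noindent\emph{Blocks.}
For each $\gamma\in\Gamma$, fix a geodesic $I_\gamma$ from $\ast$ to $\gamma\ast$. Let $m$ be a large integer. The $i$-th \emph{block} of a path is the geodesic
\[
B_i:=g_{im}\,I_{g_{im}^{-1}g_{(i+1)m}}
\]
from $x_{im}$ to $x_{(i+1)m}$. All subsegments below have vertices as endpoints. Two blocks \emph{overlap} if they contain $\kappa$-close subsegments of length at least $\beta m$. A block is \emph{rigid} if the endpoints of each of its subsegments of length at least $\beta m$ form a $2\kappa$-rigid pair.

If $\gamma J'$ and $\gamma'J'$ are both $\kappa$-close to a segment $J$, with the same matching of endpoints, then $\gamma'\gamma^{-1}$ moves the endpoints of $J$ by at most $2\kappa$. There are finitely many blocks up to translation. So there is $i_0=i_0(m)$ such that, if $B_0$ is rigid and overlaps $B_i$, then $|g_{im}|\le i_0m$.

Call a path \emph{good} if $B_0$ is rigid and overlaps no $B_i$ with $0<|i|\le i_0$. This condition depends on finitely many steps of the path. If a path is good, then $B_0$ overlaps no other block coming from a geodesic subpath that contains $g_0,\dots,g_m$.

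\smallskip\noindent\emph{Almost every $\omega$ is good for all large $m$.}
The block $B_i$ stays within $o((|i|+1)m)$ of $p([i\ell m,(i+1)\ell m])$, uniformly in $i$. So for $m$ large, $B_0$ overlaps no other block.

Let $t(\omega)$ be the least integer given by Lemma \ref{rigid} for $r=2\kappa$ and the points $\xi_\pm(\omega)$. For a.e.\ $\omega$, there is $t_0$ such that the times $j$ with $t(\tau^j\omega)\le t_0$ have positive density. Let $[x,y]$ be a subsegment of $B_0$ of length at least $\beta m$, oriented away from $\ast$. We can find such a time $j$ for which $x_j$ is within $o(m)$ of the midpoint of $[x,y]$. Then $(x\cdot\xi_-(\omega))_{x_j}$ and $(y\cdot\xi_+(\omega))_{x_j}$ are at least $\beta m/2-o(m)$, which exceeds $t_0$ for $m$ large. So $(x,y)$ is $2\kappa$-rigid. These estimates are uniform in $[x,y]$, so $B_0$ is rigid.

\smallskip\noindent\emph{Conclusion.}
Define a continuous function on paths by
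\[
\varphi:=\begin{cases}|B_0|-\kappa\beta m&\text{on good paths,}\\-\kappa|B_0|-\kappa\beta m&\text{on the other paths,}\end{cases}
\]
where $|B_0|$ is the length of $B_0$. We have $|B_0|=O(m)$, and $\int|B_0|\,d\mu\ge\bar\ell m$ by subadditivity. The measure of the set of good paths tends to $1$. We can therefore fix $m\ge\kappa/\beta$ such that $\int\varphi\,d\mu\ge\bar\ell m/2$.

For $k$ large, the sum of $\varphi(\tau^j\omega_k)$ over $0\le j<n_k$ is at least $\bar\ell mn_k/3$. So the sum over some residue class modulo $m$ is at least $\bar\ell n_k/3$. The times in this class cut the geodesic from $1$ to $\gamma_k$ into consecutive pieces of length $m$, up to a bounded remainder at each end. The corresponding blocks, together with one geodesic of length $o(n_k)$, form a polygon in $\FF$.

Let $\Sigma$ be the total length of the blocks that start at a time $j$ with $\tau^j\omega_k$ good. Let $\Sigma'$ be the total length of the other sides, and let $P$ be the number of sides. Then
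\[
\Sigma-\kappa\Sigma'-\kappa\beta mP\ge\bar\ell n_k/3-o(n_k)>0
\]
for $k$ large. By Lemma \ref{polygon}, two of the good blocks overlap. This is a contradiction.
\end{proof}

\section{Hyperbolic extensions of free groups}

\begin{proof}[Proof of Theorem \ref{extensions}]
Assertion (2) implies (3) by Theorem \ref{main}, and (3) implies (1) by \cite[Theorem 1.1]{DT18}. Assume that $E_\Gamma$ is hyperbolic. It contains no $\mathbb Z^2$, so $\Gamma$ is purely atoroidal. It remains to show that $\Gamma$ is undistorted, which follows from a standard divergence argument.

Generate $E_\Gamma$ by the $e_i$ and by lifts of the generators of $\Gamma$. There is a constant $A$ such that, for every $x\in E_\Gamma$, a geodesic from $x$ to $e_1x$ or to $e_2x$ passes within $A$ of the identity. Otherwise $e_1$ and $e_2$ would fix a common point of $\partial E_\Gamma$, whereas stabilizers of boundary points are virtually cyclic.

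Let $\gamma\in\Gamma$ have word length $n$ in $\Out$. It has a representative $\phi\in E_\Gamma$ such that the words $\phi(e_i)$ have length at most $A_1^n$, for a constant $A_1$. Apply the above to $x=\phi^{-1}$, and translate by $\phi$. For some $i$, a geodesic from $1$ to $\phi e_i\phi^{-1}=\phi(e_i)$ passes within $A$ of $\phi$. The word $\phi(e_i)$ is a path in $F_N$ with the same endpoints, and its vertices are at distance at least $|\gamma|$ from $\phi$. By \cite[Proposition III.H.1.6]{BH99}, we get
\[
|\gamma|\le\delta\log_2(A_1^n)+A+2,
\]
where $\delta$ is the hyperbolicity constant of $E_\Gamma$. So $\Gamma$ is undistorted.
\end{proof}

\end{document}
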